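\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\RP}{\mathbb R\mathrm P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\codim}{\operatorname{codim}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Spaces of holomorphic maps from projective varieties to complete intersections}
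\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Atiyah--Jones problem asks whether the space of algebraic maps $X\to Y$ of large degree has the homotopy type of the space of all continuous maps, through a range of dimensions which grows with the degree. For holomorphic maps with $\dim X\geq 2$, the known answers concern toric targets. We solve the problem when $X$ is any smooth complex projective variety and $Y$ is any smooth complete intersection whose dimension is large compared with $\dim X$ and $\deg Y$. The bound on $\dim Y$ does not depend on the degree of the maps, and the range grows linearly with that degree. We also show that these spaces of maps are irreducible and have the expected dimension.
\end{abstract}

\section{Introduction.}\label{intro}

Let $X$ and $Y$ be smooth complex projective varieties. The holomorphic maps $X\to Y$ of a given degree form a finite dimensional subspace of $\Map(X,Y)$. Segal \cite{Se} discovered that, for maps from a curve to $\CP^n$, this subspace reproduces more and more of the topology of $\Map(X,Y)$ as the degree increases. The question of when this happens, and through which dimension, is known as the Atiyah--Jones problem, after the parallel question for instantons \cite{AJ}.

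When $X$ is a curve, many targets have been treated (e.g.\ \cite{Ki}, \cite{Gu}, \cite{BHM}, \cite{DT}, \cite{DLTT}), and \cite{CJS} proposes a general framework. Browning and Sawin \cite{BS} studied the cohomology of spaces of rational curves on affine hypersurfaces of low degree by a geometric form of the circle method.

Much less is known when $\dim X\geq2$. Mostovoy \cite{Mo1}, \cite{Mo2} treated maps $\CP^m\to\CP^n$. Mostovoy and Munguia-Villanueva \cite{MV} allowed a smooth compact toric target, and Aumonier \cite{Au} allowed an arbitrary smooth projective source with target $\CP^n$. Kozlowski, Ohno and Yamaguchi \cite{KOY} obtained an analogue for maps from $\RP^m$ to toric varieties. All these proofs represent maps by the complement of a discriminant in a vector or affine space of polynomials, and then apply Vassiliev's simplicial resolution \cite{Va}.

In this paper we remove the need for such a linear description. We prove a theorem of Segal's type for maps from any smooth projective variety to any smooth complete intersection of sufficiently large dimension (Theorem \ref{main}). To our knowledge it is the first such theorem, for sources of dimension at least two, whose targets have no large group of automorphisms.

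The difficulty is that the polynomials representing a map of degree $e$ must now satisfy nonlinear equations, and the number of these equations grows like $e^{\dim X}$. Their solutions form a singular cone $Q$ in a vector space $V$. Even the dimension of $Q$ is not obvious. For maps from $\CP^2$ to a hypersurface, Browning and Yamagishi \cite{BY} determined the dimension and proved irreducibility, with a number of variables which grows with $e$. That is not enough for our purpose, since we must fix $Y$ and let $e\to\infty$.

The proof combines Vassiliev's resolution with the idea, which we take from \cite{BS}, of applying the circle method to cohomology. We build one truncated resolution over $V$. Its cohomology approximates that of the continuous maps, and its restriction to $Q$ approximates that of the holomorphic maps. The difference between the two is a family of topological ``exponential sums'', one for each nonzero linear combination $\phi$ of the equations.

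We measure $\phi$ by the rank of an associated bilinear form. If the rank is small, then $\phi$ is supported at finitely many points of $X$, and the terms of the resolution cancel in pairs because $Y$ is smooth. If the rank is large, the contribution of $\phi$ is negligible. The estimate which makes this uniform in $e$ is that the $\phi$ of rank $\rho$ depend on at most $t\rho$ parameters, where $t$ is independent of $e$.

The main results are stated in \S\ref{results}. In \S\ref{ranks} we study ranks and state the key dimension estimate (Theorem \ref{codim}). In \S\ref{resolutions} we construct the resolution, and in \S\ref{sums} we estimate the exponential sums. In \S\ref{proof} we prove the main result assuming Theorem \ref{codim}, whose proof is given in \S\ref{models}. In \S\ref{facts} we turn to real algebraic maps, prove a conjecture of \cite{AKY}, and state a problem which remains open.

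\section{Complete intersections and the main results.}\label{results}

\subsection{Polynomials representing holomorphic maps.}

\paragraph{Assumptions.}
Let $X$ be a connected smooth projective variety of dimension $m\geq1$, and let $H$ be a very ample line bundle on $X$. By generic projection we may assume that $X\subset\CP^M$ with $M\leq 2m+1$ and $H=\cO_X(1)$. Put $R_k=H^0(X,H^k)$. Choose $e_0\geq1$ such that the ideal of $X$ is generated in degrees at most $e_0$, and such that the forms of degree $k$ restrict onto $R_k$ for all $k\geq e_0$. For $X=\CP^m$ and $H=\cO(1)$ we can take $e_0=1$.

Let $Y\subset\CP^n$ be a smooth complete intersection, with equations $F=(F_1,\dots,F_c)$ of degrees $2\leq d_j\leq d$, where $c\geq1$. Define
\begin{equation}\label{constants}
t=2(2d)^{2m+1},\qquad a=(2t)^{d-1},\qquad \lambda=4ac,\qquad
J=\Big\lfloor \frac{e}{2\lambda^{d+1}}\Big\rfloor .
\end{equation}
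Note that $t\geq 2m+3$ and $\lambda\geq 8ct$. Throughout \S\S\ref{results}--\ref{models} we assume that
\begin{equation}\label{assume}
n\geq\lambda^{(d+1)^2},\qquad e\geq e_0 .
\end{equation}
Dimensions and codimensions are complex unless they are called real.

\paragraph{Spaces of polynomials.}
Put
$$
V=R_e^{\,n+1},\qquad W=\bigoplus_{j=1}^cR_{d_je},\qquad w=\dim W,\qquad v=\dim V-w .
$$
Substitution in $F$ defines a map $\bF:V\to W$, and we put $Q=\bF^{-1}(0)$. A \emph{base point} of $f\in V$ is a point $x\in X$ with $f(x)=0$. Let $Q^\circ\subset Q$ be the open set of tuples without base points. Then
$$\Hol_e(X,Y)=Q^\circ/\C^*$$
is the space of holomorphic maps $f:X\to Y$ with $f^*\cO(1)\cong H^e$. We shall often use the following standard fact.
\begin{equation}\label{interp}
R_e\to H^0(T,H^e|_T)\ \text{ is onto if $T\subset X$ is a subscheme of length $\leq e+1$.}
\end{equation}

\paragraph{Spaces of mappings.}
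If $A\subset\C^{n+1}$ is $\C^*$-invariant, the condition $f(x)\in A$ makes sense for a section $f$ of $(H^e)^{\oplus(n+1)}$. Let $\Gamma(A)$ be the space of continuous sections with all values in $A$.

Let $Y^\circ=F^{-1}(0)\setminus\{0\}$ be the punctured cone over $Y$. It is $(n-c-1)$-connected (see Lemma \ref{depth}), so $\Gamma(Y^\circ)$ is simply connected. Let $\Map_e(X,Y)$ be the space of continuous maps with $c_1(f^*\cO(1))=e\,c_1(H)$. The projection $\Gamma(Y^\circ)\to\Map_e(X,Y)$ is a principal bundle with group $\Map(X,\C^*)$. Dividing only by the identity component of this group, which is homotopy equivalent to $\C^*$, gives the universal covering $\widetilde{\Map}_e(X,Y)$. Its deck group is $H^1(X,\Z)$. The inclusion $Q^\circ\subset\Gamma(Y^\circ)$ therefore induces a map
$$
i_e:\Hol_e(X,Y)\to\widetilde{\Map}_e(X,Y).
$$
If $H^1(X,\Z)=0$, this is just the inclusion of holomorphic maps in continuous maps.

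\subsection{The main results.}

A map is called \emph{a homotopy (resp.\ homology) equivalence through dimension $N$} if it induces isomorphisms on $\pi_i$ (resp.\ $H_i(\ ,\Z)$) for all $i\leq N$.

\begin{thm}\label{main}
Under the assumptions \eqref{assume}, the map $i_e$ is a homotopy equivalence and a homology equivalence through dimension
$$2\Big\lfloor \frac{e}{2\lambda^{d+1}}\Big\rfloor-3 .$$
\end{thm}

\begin{thm}\label{geometry}
Under the assumptions \eqref{assume}, $\Hol_e(X,Y)$ is a nonempty, irreducible, normal and simply connected local complete intersection of dimension
$$(n+1)\,h^0(X,H^e)-\sum_{j=1}^c h^0(X,H^{d_je})-1 .$$
In particular this holds for $X=\CP^m$ and every $e\geq1$.
\end{thm}

\begin{rmk}
The bound on $n$ depends only on $m$, $c$ and $d$. We have not tried to make it small, and for $m=1$ it is much larger than the bound in \cite{BS}. For fixed $c$ and $d$ it is exponential in $m$. Exponential growth is unavoidable in Theorem \ref{geometry}, since the displayed number is negative for large $e$ when $n+1<\sum_j d_j^m$.
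\end{rmk}

By a theorem of Barth and Van de Ven (see \cite[\S3]{Ha}), a smooth projective variety whose dimension is large enough in terms of its degree is a complete intersection in its linear span. Hence we obtain the following.

\begin{crl}
For all $m\geq1$ and $\delta\geq2$ there are constants $N$ and $\nu>0$ with the following property. If $\dim X=m$, and $Y$ is any connected smooth projective variety of degree $\delta$ and dimension at least $N$, then for $e\geq e_0$ the map $i_e$ is a homotopy and homology equivalence through dimension $e/\nu-5$. \qed
\end{crl}

\begin{exa}
Put $N=\dim Y$. The space $\Gamma(Y^\circ)$ is $(N-2m-1)$-connected, and its next homotopy group is $H^{2m}(X,\pi_N(Y^\circ))=H_N(Y^\circ,\Z)$. So for large $e$,
$$
\pi_2(\Hol_e(X,Y))\cong\Z,\qquad \pi_{N-2m}(\Hol_e(X,Y))\cong H_N(Y^\circ,\Z),
$$
and the groups in between vanish. The rank of the second group is the primitive middle Betti number of $Y$.
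\end{exa}

\section{Ranks of linear functionals.}\label{ranks}

\begin{dfn}
Let $2\leq\delta\leq d$ and $\phi\in R_{\delta e}^*$. Let $\rho(\phi)$ be the rank of the bilinear form
$$R_e\times R_{(\delta-1)e}\to\C,\qquad (u,u')\mapsto\phi(uu').$$
Let $K_\phi\subset R_e$ and $K'_\phi\subset R_{(\delta-1)e}$ be its two kernels. Both have codimension $\rho(\phi)$, and $\rho(\phi)=0$ only if $\phi=0$. For $\phi=(\phi_1,\dots,\phi_c)\in W^*$ put
$$\|\phi\|=\max_j\rho(\phi_j),\qquad g_\phi=\phi\circ\bF:V\to\C .$$
\end{dfn}

\begin{lmm}\label{count}
The set of $\phi\in R_{\delta e}^*$ with $\rho(\phi)=\rho$ has dimension at most $t\rho$. Consequently $\dim\{\phi\in W^*:\|\phi\|\leq r\}\leq ctr$.
\end{lmm}

\begin{proof}
A tangent vector to the manifold of bilinear forms of fixed rank vanishes on the product of the two kernels. So at a smooth point $\phi$ of our set, every tangent vector annihilates the span $K_\phi K'_\phi$ of all products. It suffices to show that this span has codimension at most $t\rho$ in $R_{\delta e}$.

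Choose a monomial order on the forms on $\CP^M$. Call a monomial standard if it is not a leading monomial of the ideal of $X$. Divisors of standard monomials are standard. For $k\geq e_0$ the standard monomials of degree $k$ form a basis of $R_k$, so every nonzero element of $R_k$ has a leading standard monomial. A subspace of codimension $\rho$ misses exactly $\rho$ of these leading monomials.

Let $p=(p_0,\dots,p_M)$ be the exponent of a standard monomial of degree $\delta e$. Round each $p_i/\delta$ up or down to an integer $p_i'$ in such a way that $\sum p'_i=e$, and put $p''=p-p'$. Then $p'$ and $p''$ are standard. If $p'$ is a leading exponent of $K_\phi$ and $p''$ is one of $K'_\phi$, then $p$ is one of $K_\phi K'_\phi$.

Given $p'$, each $p_i$ has fewer than $2\delta$ possible values. Given $p''$, each $p_i$ has at most $4$ possible values. Also $p$ is determined by $M$ of its coordinates. Hence $K_\phi K'_\phi$ misses at most $((2\delta)^M+4^M)\rho\leq t\rho$ leading monomials.
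\end{proof}

The next lemma is essentially due to Buczy\'nska and Buczy\'nski \cite{BB}. We include the short proof.

\begin{lmm}\label{finite}
If $\phi\in R_{\delta e}^*$ and $\rho=\rho(\phi)<e$, then $\phi$ factors through the restriction to a finite subscheme $T\subset X$ of length $\rho$.
\end{lmm}

\begin{proof}
We may assume $\phi\neq0$. Regard $\phi$ as a functional on the forms of degree $\delta e$ on $\CP^M$. Let $I$ be the largest homogeneous ideal whose part of degree $\delta e$ is $\ker\phi$, and let $h$ be the Hilbert function of the quotient ring. Then $h(k)=h(\delta e-k)$ and $h(e)=\rho$.

By Macaulay's theorem, $h(k)\leq k$ implies $h(k+1)\leq h(k)$ (see \cite[\S\S4.2--4.3]{BH} for this and for Gotzmann's theorems). So $h$ is non-increasing from $e$ on. If $\delta\geq3$, the equality $h(\delta e-e)=\rho$ gives $h(e+1)=\rho$. If $\delta=2$, then $h(e-1)=h(e+1)\leq\rho\leq e-1$, so $h(e)\leq h(e-1)$, and again $h(e+1)=\rho$.

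By Gotzmann's persistence and regularity theorems, the ideal generated by $I_e$ agrees in degrees $\geq e$ with the ideal of a finite scheme $T$ of length $\rho$. Since $I$ contains the ideal of $X$ and $e\geq e_0$, we have $T\subset X$.
\end{proof}

\begin{dfn}\label{small}
Put $r_0=\lambda^{d+1}J/c$, so that $4J\leq r_0\leq e/(2c)$. A nonzero $\phi\in W^*$ is \emph{small} if $\|\phi\|\leq r_0$, and \emph{large} otherwise. By Lemma \ref{finite}, a small $\phi$ factors through the restriction to a finite subscheme of length at most $c\|\phi\|\leq e/2$.
\end{dfn}

The following definition is needed only because the degrees $d_j$ may be different.

\begin{dfn}\label{adapted}
For $0\neq\phi\in W^*$, choose an index $j$ which maximizes $\lambda^{d_j}\rho(\phi_j)$, and put $\rho^\flat=\rho(\phi_j)$. Let $\phi^\flat$ be obtained from $\phi$ by replacing $\phi_i$ by $0$ whenever $d_i\neq d_j$. Let $K(\phi)\subset R_e$ be the intersection of the $K_{\phi_i}$ with $d_i>d_j$. The choice of $j$ gives
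\begin{equation}\label{lead}
\rho^\flat\geq\lambda^{-d}\|\phi\|,\qquad \codim K(\phi)\leq c\rho^\flat/\lambda=\rho^\flat/(4a).
\end{equation}
A linear subspace $K\subset K(\phi)$ is \emph{adapted to} $\phi$ if its codimension in $R_e$ is at most $\rho^\flat/(2a)$.
\end{dfn}

If $K$ is adapted and $d_i>d_j$, then $\phi_i(F_i(f))$ is unchanged when an element of $K^{n+1}$ is added to $f$. Hence on each coset of $K^{n+1}$, the function $g_\phi$ is a polynomial of degree at most $d_j$, and its part of degree $d_j$ is $g_{\phi^\flat}|K^{n+1}$.

\begin{thm}\label{codim}
\begin{enumerate}
\item[\rm(i)] If $S\subset X$ is a set of at most $e+1$ points, then $\{f\in Q:f|_S=0\}$ has codimension at least $w+(2m+2)|S|$ in $V$.
\item[\rm(ii)] If $\phi\neq0$ and $K$ is adapted to $\phi$, then the critical locus of $g_{\phi^\flat}|K^{n+1}$ has codimension at least $\lambda\|\phi\|/2$ in $K^{n+1}$.
\item[\rm(iii)] If $\phi\neq0$, then $\{f\in Q:dg_\phi(f)=0\}$ has codimension at least $w+\lambda\|\phi\|/2$ in $V$.
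\end{enumerate}
\end{thm}

The proof is deferred to \S\ref{models}. Let $\Sigma\subset Q$ be the closed set on which $d\bF$ is not surjective.

\begin{crl}\label{cone}
The cone $Q$ is a complete intersection of dimension $v$. For $1\leq l\leq e+1$, the tuples with at least $l$ base points have codimension at least $(m+2)l$ in $Q$. The set $\Sigma$ has codimension at least $2$ in $Q$, and $\Sigma\cap Q^\circ$ has codimension at least $4J$.
\end{crl}

\begin{proof}
The first two assertions follow from Theorem \ref{codim}(i), by taking $S$ empty and by letting $S$ vary.

If $f\in\Sigma$, then $dg_\phi(f)=0$ for some $\phi\neq0$. By Theorem \ref{codim}(iii) and Lemma \ref{count}, the $\phi$ with $\|\phi\|=r$ account for a subset of codimension at least $(\lambda/2-ct)r\geq 3r$ in $Q$. If $f\in Q^\circ$, the Jacobian of $F$ is surjective at every value of $f$. By \eqref{interp}, $d\bF_f$ is then surjective after restriction to any finite scheme of length at most $e$. So $\phi$ must be large, and $r>r_0\geq4J$.
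\end{proof}

We also recall the theorem of Hamm and L\^e on the homotopical depth of complete intersections.

\begin{lmm}[\cite{HL}]\label{depth}
If $A$ is a complex local complete intersection of pure dimension, and $B\subset A$ is a closed subvariety of codimension at least $k$, then the pair $(A,A\setminus B)$ is $(k-1)$-connected. \qed
\end{lmm}

\section{Truncated simplicial resolutions.}\label{resolutions}

Fix a prime $p$. In \S\S\ref{resolutions}--\ref{sums}, all homology and cohomology has coefficients in $\Z/p$, and $H_c^*$ denotes cohomology with compact supports. We apply $H_c^*$ to locally compact semialgebraic sets. We use freely the exact sequence of a closed subset, the Leray spectral sequence, and the vanishing of $H_c^q$ above the real dimension. In particular, if a family has real $b$-dimensional base and all its fibres have $H_c^q=0$ for $q>k$, then its total space has $H_c^q=0$ for $q>k+b$. A closed half-space has $H_c^*=0$.

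\paragraph{Gysin maps.}
The following construction is the Fourier--Sato transform \cite[\S3.7]{KS} in elementary form. Gysin maps are used to compare resolutions in a similar way in \cite{DT}.

\begin{lmm}\label{gysin}
Let $u:P\to E$ be a continuous semialgebraic map to an oriented real vector space of real dimension $k$. Put
$$\Omega=\{(y,\phi)\in P\times E^*:\phi(u(y))\geq0\},\qquad \Omega'=\Omega\setminus(P\times\{0\}).$$
There is a long exact sequence
$$
\cdots\to H_c^q(\Omega')\to H_c^{q-k}(u^{-1}(0))\xrightarrow{\ \gamma\ }H_c^q(P)\to H_c^{q+1}(\Omega')\to\cdots,
$$
natural for open and for closed subsets of $P$. If $u$ is a trivial bundle, then $\gamma$ is an isomorphism. If $P$ is an oriented manifold and $u$ is a submersion along $u^{-1}(0)$, then $\gamma$ is, up to sign, Poincar\'e dual to the map on homology induced by $u^{-1}(0)\subset P$.
\end{lmm}

\begin{proof}
The fibre of $\Omega\to P$ over $y$ is $E^*$ if $u(y)=0$, and is a closed half-space otherwise. So $H_c^q(\Omega)\cong H_c^{q-k}(u^{-1}(0))$. The sequence is that of the closed subset $P\times\{0\}\subset\Omega$. If $u$ is a trivial bundle, each fibre of $\Omega'\to E^*\setminus\{0\}$ is a product with a closed half-space, so $H_c^*(\Omega')=0$. The last assertion follows by naturality from the case of a tubular neighbourhood of $u^{-1}(0)$.
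\end{proof}

\paragraph{A neighbourhood of the cone.}
For small $\epsilon>0$ put
$$
U=\{z\in\C^{n+1}:|F_j(z)|<\epsilon|z|^{d_j}\text{ for all }j\},\qquad Z=\C^{n+1}\setminus U .
$$
These sets are $\C^*$-invariant, and $Z\cap F^{-1}(0)=\{0\}$.

\begin{lmm}\label{tube}
\begin{enumerate}
\item[\rm(i)] The inclusion $Y^\circ\subset U$ is a homotopy equivalence, and $F:U\to\C^c$ is a submersion and a trivial bundle.
\item[\rm(ii)] There is a closed $\C^*$-invariant semialgebraic set $Z'\subset Z$, containing $0$ and of real codimension at least $n-c$ in $\C^{n+1}$, such that $H_c^*(Z)\to H_c^*(Z')$ is an isomorphism.
\end{enumerate}
\end{lmm}

\begin{proof}
(i) The restriction of $F$ to the unit sphere is a submersion along its zero set, because the radial direction is tangent to $Y^\circ$. By Ehresmann's theorem and homogeneity, $(F,|z|)$ makes $U$ a trivial bundle over $\{(y,r):r>0,\ |y_j|<\epsilon r^{d_j}\}$. This set is a trivial bundle over $\C^c$ whose fibre is an open interval.

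(ii) The compact set $B=(Z\setminus\{0\})/\C^*$ is a deformation retract of $\CP^n\setminus Y$. The latter is covered by $c$ affine open sets with affine intersections, so its homology vanishes above $k=n+c-1$. Triangulate $B$ semialgebraically. Let $B'$ consist of the $k$-skeleton together with a set of $(k+1)$-simplices whose boundaries form a basis of the mod $p$ boundaries in degree $k$. Then $B'\subset B$ is a mod $p$ homology isomorphism. Let $Z'$ be the complex cone over $B'$. Its real dimension is at most $n+c+2$.
\end{proof}

We put $U'=\C^{n+1}\setminus Z'$.

\paragraph{The resolution.}
Let $\mathcal M$ be the space of finite nonnegative measures on $X$ supported on at most $J$ points, including the zero measure, with the weak topology. Finitely many moments embed it as a closed semialgebraic set of real dimension $(2m+1)J$.

\begin{dfn}
Let $V'\supset V$ be a finite dimensional real vector space of continuous semialgebraic sections of $(H^e)^{\oplus(n+1)}$. For $A=Z$ or $A=Z'$ put
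$$
\mathcal R(V',A)=\{(f,\mu)\in V'\times\mathcal M: f(x)\in A\text{ for all }x\in\operatorname{supp}\mu\}.
$$
This is a closed subset of $V'\times\mathcal M$. Let $\mathcal R(Q)\subset\mathcal R(V,Z)$ be the part lying over $Q$.
\end{dfn}

This is the cone over Vassiliev's resolution of the discriminant, truncated as in \cite{Mo2}. If $f$ never takes a value in $A$, then $\mu$ must be $0$. So $V'\cap\Gamma(\C^{n+1}\setminus A)$ is an open subset of $\mathcal R(V',A)$, and $Q^\circ$ is an open subset of $\mathcal R(Q)$.

\begin{lmm}\label{resolve}
\begin{enumerate}
\item[\rm(i)] $H_c^q(Q^\circ)\to H_c^q(\mathcal R(Q))$ is an isomorphism for $q>2v-3J$.
\item[\rm(ii)] $H_c^q(V'\cap\Gamma(U'))\to H_c^q(\mathcal R(V',Z'))$ is an isomorphism for $q>\dim_\R V'-3J$.
\item[\rm(iii)] The restriction $H_c^*(\mathcal R(V,Z))\to H_c^*(\mathcal R(V,Z'))$ is an isomorphism. So is the Gysin map from $H_c^*(\mathcal R(V,Z'))$ to $H_c^*(\mathcal R(V',Z'))$ defined by the projection to $V'/V$.
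\end{enumerate}
\end{lmm}

\begin{proof}
If $f\in Q$ has exactly $l$ base points and $1\leq l\leq J$, the fibre of $\mathcal R(Q)$ over $f$ is $[0,\infty)^l$, which has $H_c^*=0$. By Corollary \ref{cone}, the $f$ with more than $J$ base points have real codimension at least $(2m+4)(J+1)$. Every fibre has real dimension at most $(2m+1)J$. This proves (i).

The proof of (ii) is the same. By \eqref{interp}, the $f\in V'$ which take values in $Z'$ at more than $J$ points have real codimension at least $(n-c-2m)(J+1)\geq(2m+4)(J+1)$.

For (iii), project to $\mathcal M$. By \eqref{interp}, the fibre of $\mathcal R(V,A)$ over a measure with support $S$ is the product of $A^S$ with a vector space. The fibre of $\mathcal R(V',A)$ is the product of this with $V'/V$. So both maps are isomorphisms on each fibre, by Lemmas \ref{tube}(ii) and \ref{gysin}.
\end{proof}

\section{Topological exponential sums.}\label{sums}

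Apply Lemma \ref{gysin} to $\bF:\mathcal R(V,Z)\to W$, identifying $W^*$ with the real dual of $W$ by taking real parts. This section proves the following key result.

\begin{thm}\label{key}
The Gysin map $H_c^{q-2w}(\mathcal R(Q))\to H_c^q(\mathcal R(V,Z))$ is an isomorphism for $q>2\dim V-2J$.
\end{thm}

We must study the fibres of $\Omega'\to W^*\setminus\{0\}$, namely the sets
$$
\Omega_\phi=\{(f,\mu)\in\mathcal R(V,Z):\Re g_\phi(f)\geq0\}.
$$
Their cohomology plays the part of an exponential sum. The first lemma is the analogue of the usual bound for such a sum in terms of the singular locus (cf.\ \cite{Bi}, \cite{Ka}).

\begin{lmm}\label{minor}
Let $\phi\neq0$, let $K$ be adapted to $\phi$, and let $A\subset V$ be a coset of $K^{n+1}$. Then
$$H_c^q(A\cap\{\Re g_\phi\geq0\})=0\qquad\text{for }q>2\dim A-\lambda\|\phi\|/2 .$$
\end{lmm}

\begin{proof}
Put $\beta=\lambda\|\phi\|/2$, which is an integer. By Theorem \ref{codim}(ii) and Bertini's theorem, the restriction of $g_{\phi^\flat}$ to a general $\beta$-dimensional subspace of $K^{n+1}$ has no critical point except $0$. Foliate $A$ by the cosets of this subspace. On each of them, $g_\phi$ is a polynomial $g:\C^\beta\to\C$ whose top degree part has an isolated critical point.

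It follows that $g$ has finitely many critical points and that $|\nabla g|\to\infty$ at infinity. So Morse theory applies to $\Re g$ (cf.\ \cite{Br}). The local relative homology at each critical point is that of a ball modulo a Milnor fibre, which is concentrated in degree $\beta$. Hence $H_i(\C^\beta,\{\Re g<0\})=0$ for $i<\beta$. By duality, $H_c^q(\{\Re g\geq0\})=0$ for $q>\beta$. The space of leaves has real dimension $2(\dim A-\beta)$, and the lemma follows.
\end{proof}

Now let $\phi$ be small, and let $T$ be a finite scheme through which it factors, as in Definition \ref{small}. Trivialize $H$ near $T$. Then
$$g_\phi(f)=\sum_{x\in T}\phi_x\big(F(f|_{T_x})\big),$$
where $T_x$ is the component of $T$ at $x$, and $\phi_x$ is a linear functional on $\cO_{T_x}^{\,c}$. After discarding components of $T$, we may assume that every $\phi_x$ is nonzero.

\begin{lmm}\label{major}
Let $x_0\in T$, and let $S\subset X\setminus\{x_0\}$ have at most $J$ points. Then the set
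$$
\{f\in V: f(x_0)\in U,\ f(x)\in Z\text{ for all }x\in S,\ \Re g_\phi(f)\geq0\}
$$
has $H_c^*=0$.
\end{lmm}

\begin{proof}
The scheme $T\cup S$ has length at most $e/2+J\leq e$. By \eqref{interp}, the restriction $\xi=f|_{T_{x_0}}\in\cO_{T_{x_0}}^{\,n+1}$ can be varied independently of the restrictions of $f$ to the other components. Fix the latter. It then suffices to show that, for every $\theta\in\R$, the set
$$
D_\theta=\{\xi:\xi(x_0)\in U,\ \Re\phi_{x_0}(F(\xi))\geq\theta\}
$$
has $H_c^*=0$.

Since $dF$ is surjective on $U$, lifting along a composition series of $\cO_{T_{x_0}}$ shows that $\xi\mapsto(\xi(x_0),F(\xi))$ is a tower of complex affine bundles over $U\times_{\C^c}\cO_{T_{x_0}}^{\,c}$. By Lemma \ref{tube}(i), this fibre product is $Y^\circ\times\cO_{T_{x_0}}^{\,c}$. So $D_\theta$ is a tower of affine bundles over the product of $Y^\circ$ with a closed half-space.
\end{proof}

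\begin{lmm}\label{omega}
For every $\phi\neq0$, $H_c^q(\Omega_\phi)=0$ when $q>2\dim V-2ct\|\phi\|-2J$.
\end{lmm}

\begin{proof}
First suppose that $\phi$ is large. Then \eqref{lead} gives $\rho^\flat>\lambda^{-d}r_0=4aJ$. Fix $\mu\in\mathcal M$ with support $S$, and put $K=\{u\in K(\phi):u|_S=0\}$. Its codimension is at most $\rho^\flat/(4a)+J$, so $K$ is adapted to $\phi$. The condition $f(S)\subset Z$ depends only on the coset of $f$ modulo $K^{n+1}$. By Lemma \ref{minor}, $H_c^q(\Omega_\phi)$ vanishes for
$$q>2\dim V+(2m+1)J-\lambda\|\phi\|/2 .$$
Since $\lambda/2\geq4ct$ and $\|\phi\|\geq J$, we have $\lambda\|\phi\|/2\geq2ct\|\phi\|+(2m+3)J$. This proves the assertion for large $\phi$.

Now suppose that $\phi$ is small, and fix $x_0\in T$. Stratify $\mathcal M$ by the number $l$ of points of $\operatorname{supp}\mu\setminus\{x_0\}$. The conditions $l\leq l_0$ are closed. On each stratum, deleting the mass at $x_0$ is a continuous map $\mu\mapsto\mu'$. Fix $\mu'$, let $S$ be its support, and consider the fibre of $\Omega_\phi$ over $\mu'$.

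If $l<J$, the mass at $x_0$ ranges over $[0,\infty)$ when $f(x_0)\in Z$, and is $0$ when $f(x_0)\in U$. Since $H_c^*([0,\infty))=0$, the fibre has the same $H_c^*$ as the set in Lemma \ref{major}. So these strata contribute nothing.

If $l=J$, the fibre is $\{f\in V:f(S)\subset Z,\ \Re g_\phi(f)\geq0\}$. By Lemma \ref{major} and the exact sequence of a closed subset, we may drop the conditions $f(x)\in Z$ for $x\in S\cap T$, one at a time, without changing $H_c^*$. Put $S_1=S\setminus T$. By \eqref{interp}, the remaining set is a product $Z^{S_1}\times D$, where
$$\{f\in V:\Re g_\phi(f)\geq0\}\cong(\C^{n+1})^{S_1}\times D .$$
By Lemma \ref{minor} with $K=K(\phi)$, the left side has $H_c^q=0$ for $q>2\dim V-\lambda\|\phi\|/2$. By Lemma \ref{tube}(ii), replacing a factor $\C^{n+1}$ by $Z$ lowers this bound by at least $n-c$. So the fibre has $H_c^q=0$ for
$$q>2\dim V-\lambda\|\phi\|/2-(n-c)|S_1| .$$
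Now $|S\cap T|\leq c\|\phi\|$, and so $\lambda\|\phi\|/2\geq2ct\|\phi\|+(2m+3)|S\cap T|$. Also $n-c\geq2m+3$. Hence the fibre has $H_c^q=0$ for $q>2\dim V-2ct\|\phi\|-(2m+3)J$. The measures $\mu'$ form a set of real dimension $(2m+1)J$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Stratify $W^*\setminus\{0\}$ by $\|\phi\|$. By Lemma \ref{count}, the stratum $\|\phi\|=r$ has real dimension at most $2ctr$. So Lemma \ref{omega} gives $H_c^q(\Omega')=0$ for $q>2\dim V-2J$. Now apply Lemma \ref{gysin}.
\end{proof}

\section{The proof of the main result.}\label{proof}

In this section we prove Theorems \ref{geometry} and \ref{main}, assuming Theorem \ref{codim}.

\begin{proof}[Proof of Theorem \ref{geometry}]
By Corollary \ref{cone}, $Q$ is a complete intersection which is smooth in codimension one. So it is normal. Being a cone, it is contractible, and in particular connected, so it is irreducible. The closed set $Q\setminus Q^\circ$ has codimension at least $m+2\geq3$. Hence $Q^\circ$ is nonempty, and it is simply connected by Lemma \ref{depth}. These properties pass to the quotient by the free action of $\C^*$.
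\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $J\geq2$. Let $i\leq2J-2$, fix a prime $p$, and use coefficients in $\Z/p$.

Let $Q^{\rm sm}=Q^\circ\setminus\Sigma$. This is a manifold, along which $\bF$ is a submersion. By Corollary \ref{cone}, its complement in $Q^\circ$ has codimension at least $4J$. So the maps
$$
H_c^{2v-i}(Q^{\rm sm})\to H_c^{2v-i}(Q^\circ),\qquad H_i(Q^{\rm sm})\to H_i(Q^\circ)
$$
are isomorphisms, the first for dimensional reasons and the second by Lemma \ref{depth}.

Let $V'\supset V$ be as in \S\ref{resolutions}, with real dimension $N'$. By Lemma \ref{resolve} and Theorem \ref{key}, all of the following maps are isomorphisms:
\begin{align*}
H_i(Q^{\rm sm})&\cong H_c^{2v-i}(Q^{\rm sm})\to H_c^{2v-i}(\mathcal R(Q))
\xrightarrow{\ \gamma\ }H_c^{2\dim V-i}(\mathcal R(V,Z))\\
&\to H_c^{2\dim V-i}(\mathcal R(V,Z'))\xrightarrow{\ \gamma\ }H_c^{N'-i}(\mathcal R(V',Z'))\\
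&\leftarrow H_c^{N'-i}(V'\cap\Gamma(U'))\cong H_i(V'\cap\Gamma(U')).
\end{align*}
The manifold $(V\cap\Gamma(U))\setminus\Sigma$ is open in both $\mathcal R(V,Z)$ and $\mathcal R(V,Z')$, and it meets $Q$ in $Q^{\rm sm}$. Apply the naturality in Lemma \ref{gysin} to this open set and to $V'\cap\Gamma(U')$. It shows that the composite isomorphism is, up to sign, induced by the inclusion $Q^{\rm sm}\subset V'\cap\Gamma(U')$.

By the Stone--Weierstrass theorem, the union of the spaces $V'$ is dense in the space of continuous sections. Since $\Gamma(U')$ is open there, it is weakly equivalent to the colimit of the $V'\cap\Gamma(U')$. Hence $H_i(Q^\circ)\to H_i(\Gamma(U'))$ is an isomorphism.

By Lemma \ref{tube} and Poincar\'e duality, $Y^\circ\subset U'$ is a mod $p$ homology isomorphism. Both spaces have the homotopy type of finite complexes and are $(n-c-2)$-connected. By Serre's theory, the homotopy groups of the homotopy fibre are finite of order prime to $p$. Induction over the cells of $X$ gives the same conclusion for $\Gamma(Y^\circ)\to\Gamma(U')$. These two spaces are simply connected, so this map is a mod $p$ homology isomorphism.

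We have shown that $Q^\circ\to\Gamma(Y^\circ)$ is an isomorphism on $H_i(\ ,\Z/p)$ for $i\leq2J-2$ and every $p$. The integral homology groups of both spaces are finitely generated, so the relative integral homology vanishes through dimension $2J-2$. Both spaces are simply connected, so the map is $(2J-2)$-connected. Finally, $i_e$ is obtained from this map by dividing by $\C^*$ and by the identity component of $\Map(X,\C^*)$. So $i_e$ is also $(2J-2)$-connected.
\end{proof}

\section{Model equations.}\label{models}

It remains to prove Theorem \ref{codim}. We show that $F$ specializes to any system of forms in $b=\lambda^{d+2}$ variables, and then choose a system for which the estimates are easy. Results like the next lemma go back to \cite{HMP} and \cite{St}; see also \cite{KZ}.

Let $P$ be the space of systems $G=(G_1,\dots,G_c)$ of forms of degrees $d_1,\dots,d_c$ on $\C^b$. By \eqref{assume}, $\dim P\leq cb^d\leq n-c$.

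\begin{lmm}\label{universal}
The map $\operatorname{Hom}(\C^b,\C^{n+1})\to P$, $\Lambda\mapsto F\circ\Lambda$, is dominant.
\end{lmm}

\begin{proof}
For $0\neq\psi\in P^*$, let $C_\psi$ be the critical locus of $\Lambda\mapsto\psi(F\circ\Lambda)$. We claim that $\codim C_\psi\geq n+1-c$. Since $n+1-c>\dim P$, the claim implies that some $\Lambda$ lies in no $C_\psi$. The map is a submersion at such a $\Lambda$.

Replacing equations by their top degree parts cannot decrease the dimension of their zero set. So we may assume that $\psi$ involves only the forms of a single degree. Then $C_\psi$ is a cone, and its dimension is an upper semicontinuous, $GL_b$-invariant function of $[\psi]$. By Borel's fixed point theorem, we may therefore assume that $\psi$ is a highest weight vector. This means that $\psi(G)=\sum_j\theta_jG_j(\varepsilon)$ for a nonzero vector $\varepsilon\in\C^b$ and scalars $\theta_j$, not all zero.

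In this case $C_\psi$ consists of the $\Lambda$ for which $\Lambda\varepsilon$ is a critical point of $\sum\theta_jF_j$. As $Y$ is smooth, the cone of such critical points meets $F^{-1}(0)$ only at $0$. So it has dimension at most $c$, and the claim follows.
\end{proof}

A form $G$ of degree $\delta$ in $k$ variables defines a map $\bG:R_e^{\,k}\to R_{\delta e}$. Call $G$ \emph{flat} if every nonempty fibre of $\bG$ has codimension $\dim R_{\delta e}$. By homogeneity it suffices to check the fibre over $0$. If $G$ is flat, taking preimages under $\bG$ does not decrease codimension.

\begin{lmm}\label{flat}
For $1\leq\delta\leq d$ there is a flat form of degree $\delta$ in at most $(2t)^{\delta-1}$ variables.
\end{lmm}

\begin{proof}
For $\delta=1$ take a single variable. For $\delta\geq2$ put $G=\sum_{i=1}^ty_iG'_i$. Here the $G'_i$ are copies of a flat form of degree $\delta-1$ in disjoint sets of variables, and the $y_i$ are new variables. Put $R'=R_{(\delta-1)e}$. It suffices to show that
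$$
\Big\{(y,g)\in R_e^{\,t}\times (R')^{t}:\sum y_ig_i=0\Big\}
$$
has codimension at least $\dim R_{\delta e}$.

A functional $\phi\in R_{\delta e}^*$ annihilates the image of $y\mapsto\sum y_ig_i$ exactly when every $g_i$ lies in $K'_\phi$. This imposes $t\rho(\phi)$ conditions on $g$. By Lemma \ref{count}, the set of such pairs $(g,\phi)$ has dimension at most $t\dim R'$. So the $g$ for which $y\mapsto\sum y_ig_i$ has corank $k$ have codimension at least $k$. For these $g$, the kernel has codimension $\dim R_{\delta e}-k$. Adding the two codimensions gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codim}]
Fix $S$, $\phi$ and $K$ as in the statement, and let $j$ be the index chosen in Definition \ref{adapted}. For any system $G$ of forms of degrees $d_1,\dots,d_c$ in $k$ variables, define three closed cones:
\begin{align*}
C_1(G)&=\{f\in R_e^{\,k}:\bG(f)=0,\ f|_S=0\},\\
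C_2(G)&=\{f\in K^k: d(\phi^\flat\circ\bG)_f\text{ vanishes on }K^k\}\subset K^k,\\
C_3(G)&=\{f\in R_e^{\,k}:\bG(f)=0,\ d(\phi^\flat\circ\bG)_f\text{ vanishes on }K^k\}.
\end{align*}
The sets in (i) and (ii) are $C_1(F)$ and $C_2(F)$. For (iii), take $K=K(\phi)$ and restrict the equation $dg_\phi(f)=0$ to directions in $K^{n+1}$. This removes the terms with $d_i>d_j$. The parts of degree $d_j-1$ of the resulting equations, together with $\bF(f)=0$, define $C_3(F)$. So the set in (iii) has dimension at most $\dim C_3(F)$.

Let $\Lambda:\C^b\to\C^{n+1}$ be injective. The preimage of $C_\nu(F)$ under $\Lambda$ lies in $C_\nu(F\circ\Lambda)$, and taking the preimage of a closed cone under a linear map does not increase its codimension. Hence $\codim C_\nu(F)\geq\codim C_\nu(F\circ\Lambda)$. Moreover, a lower bound on $\codim C_\nu(G)$ is an open condition on $G\in P$, because these sets are cones. By Lemma \ref{universal}, it therefore suffices to verify the three bounds for one system $G\in P$.

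Put $s=\lambda^{d+1}$, and take
$$
G_i=G_i^0+\sum_{l=1}^sy_{il}\,G'_{il}\qquad(1\leq i\leq c).
$$
Here $G_i^0$ and $G'_{il}$ are flat forms of degrees $d_i$ and $d_i-1$, given by Lemma \ref{flat}, and the $y_{il}$ are variables. All the summands use disjoint sets of variables. Each summand uses at most $a$ variables, and $ca(s+1)\leq b/2$. So at least $2m+2$ of the $b$ variables do not occur in $G$.

When all other variables are fixed, the equation $\bG(f)=0$ imposes codimension at least $w$ on the variables of the $G_i^0$. By \eqref{interp}, the condition $f|_S=0$ imposes at least $(2m+2)|S|$ further conditions on the unused variables. This proves (i).

Let $\kappa$ be the codimension of $K$ in $R_e$, so that $a\kappa\leq\rho^\flat/2$. The derivative of $\phi^\flat\circ\bG$ with respect to $y_{jl}$ vanishes on $K$ exactly when
$$\phi_j\big(u\,\bG'_{jl}(f)\big)=0\qquad\text{for all }u\in K .$$
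This confines $\bG'_{jl}(f)$ to a linear subspace of codimension at least $\rho^\flat-\kappa$. By flatness, it imposes codimension at least $\rho^\flat-\kappa$ on the variables of $G'_{jl}$. There are at most $a-1$ of these variables. So if they are restricted to lie in $K$, the codimension is still at least $\rho^\flat-a\kappa\geq\rho^\flat/2$.

The $s$ conditions obtained in this way involve disjoint sets of variables, none of which occurs in a $G_i^0$. By \eqref{lead}, $s\rho^\flat/2\geq\lambda\|\phi\|/2$. Hence
$$\codim C_2(G)\geq\lambda\|\phi\|/2,\qquad\codim C_3(G)\geq w+\lambda\|\phi\|/2,$$
which proves (ii) and (iii).
\end{proof}

\section{Some facts and a conjecture.}\label{facts}

\paragraph{Tuples of polynomials and real algebraic maps.}
A real algebraic map can have many representing tuples of a given degree. For this reason the approximation theorems of \cite{AKY} and \cite{KOY} concern tuples rather than maps, and both papers conjecture that the distinction does not affect the homotopy type. We record a proof for the case of \cite{AKY}, where the target is $\RP^n$. It is independent of the rest of this paper.

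Let $m,n,k\geq1$ be arbitrary. Let $A_k$ be the space of $(n+1)$-tuples $f$ of real forms of degree $k$ on $\R^{m+1}$ which have no common zero except $0$ and satisfy $f(1,0,\dots,0)=(1,0,\dots,0)$. Let $\Alg_k^*$ be its image in the space of based maps $\RP^m\to\RP^n$, with the compact-open topology.

\begin{prp}[cf.\ {\cite[Conjecture 3.8]{AKY}}]
The projection $\Psi:A_k\to\Alg_k^*$ is a homotopy equivalence.
\end{prp}

\begin{proof}
Each $h\in\Alg_k^*$ has a unique based lift $\tilde h:S^m\to S^n$, which depends continuously on $h$. For $0<\theta\leq1$, let $C(h,\theta)$ be the set of $f\in A_k$ such that the angle between $f(x)$ and $\tilde h(x)$ is less than $\theta$ for all $x\in S^m$. This set is convex and contains $\Psi^{-1}(h)$. For fixed $f$, the condition $f\in C(h,\theta)$ is open in $(h,\theta)$.

A partition of unity therefore gives a continuous map $\sigma:\Alg^*_k\times(0,1]\to A_k$ with $\sigma(h,\theta)\in C(h,\theta)$. As $\theta\to0$, the maps $\Psi\sigma(h,\theta)$ converge to $h$, uniformly in $h$. So $\Psi\sigma(\ ,1)$ is homotopic to the identity. Since $f$ and $\sigma(\Psi f,1)$ both lie in the convex set $C(\Psi f,1)$, the other composite is also homotopic to the identity.
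\end{proof}

The proof depends on convexity. It does not settle the version of the conjecture in \cite{KOY}, where the polynomials have complex coefficients.

\paragraph{A real analogue of the main theorem.}
Return to the assumptions \eqref{assume}, with $X=\CP^m$ and $H=\cO(1)$. Let $Q_\R\subset Q$ consist of the tuples with no base point in $\RP^m$. This is the counterpart, for the target $Y$, of the spaces of tuples studied in \cite{KOY}.

\begin{conj}
The natural map $Q_\R/\C^*\to\Map(\RP^m,Y)$ is a homotopy equivalence onto a path component through a range of dimensions which tends to infinity with $e$.
\end{conj}

Our argument does not prove this. The space $Q_\R$ contains tuples with non-real base points, and it is singular along them, in a codimension which stays bounded as $e\to\infty$. So its homology cannot be read off from its cohomology with compact supports, as was done for $Q^\circ$ in \S\ref{proof}.

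\end{document}
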